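\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,paralist,cite}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{{\rm d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Polarity in the critical dimension]{Polarity of points for Gaussian fields in the critical dimension via correlation bounds}
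\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Points are shown to be polar in the critical dimension for anisotropic Gaussian random fields with i.i.d.\ components, under the standard two-point conditions alone. No strong local nondeterminism, stationarity or harmonizable representation is assumed. More generally, for a Gaussian field whose canonical metric space is compact, doubling and of finite critical Hausdorff measure, we find a correlation bound for the increments that is necessary and sufficient for nonzero points to be polar. The proof gives a Besicovitch--Federer theorem for Gaussian projections of Hilbert space, where the theorem is known to fail for continuous projections. As applications, we settle the critical case for linear stochastic wave equations over the full range of Riesz noises, and we exclude double points in their critical dimension.
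\end{abstract}
\maketitle

\section{Introduction}

One of the first questions about an $\R^d$-valued process $X=\{X(t)\}_{t\in I}$ is whether it visits a given point. A Borel set $F\subset\R^d$ is \emph{polar} if $\P\{X(I)\cap F\ne\varnothing\}=0$. For Brownian motion on $[1,2]$, points are polar exactly when $d\ge2$. A first moment estimate proves this for $d\ge 3$, but not in the critical dimension $d=2$.

In this paper $X=(X_1,\dots,X_d)$ is a centered Gaussian field with continuous paths and i.i.d.\ components, and $\sigma(t,s)=\|X_1(t)-X_1(s)\|_2$ is its canonical metric. Let $I\subset \R^N$ be a compact box with nonempty interior, let $H_1,\dots,H_N\in(0,1]$, and put $Q=\sum_{j}1/H_j$. The usual hypotheses in the study of hitting probabilities are
\begin{equation}\label{C1}
 \sigma(t,s)\asymp\rho(t,s):=\sum_{j=1}^N|t^j-s^j|^{H_j}\qquad\forall t,s\in I
\end{equation}
and, for some $c_0>0$,
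\begin{equation}\label{C2}
 \Var(X_1(t)\,|\,X_1(s))\ge c_0\Var(X_1(t)-X_1(s))\qquad\forall t,s\in I.
\end{equation}
Under these conditions, with all $H_j<1$, Bierm\'e, Lacaux and Xiao \cite{BLX,X09} proved that
\begin{equation}\label{BLX}
 \mathrm{Cap}_{d-Q}(F)\lesssim\P\{X(I)\cap F\neq\varnothing\}\lesssim\cH^{d-Q}(F)
\end{equation}
for compact subsets $F$ of a fixed ball. Here $\mathrm{Cap}$ is Bessel--Riesz capacity and $\cH$ is Hausdorff measure. So points are polar if $d>Q$ and non-polar if $d<Q$. For $d=Q$, \eqref{BLX} says nothing about points, and the question of their polarity has remained open in this generality; see \cite[Section 7]{X09} and \cite[Section 1]{DMX}.

The critical case is known for fields with more structure. These include the Brownian sheet \cite{OP,KS}, the random string \cite{MT}, and some nonlinear SPDEs \cite{DN,LX}. The most general Gaussian result is due to Dalang, Mueller and Xiao \cite{DMX}, who extended a covering argument of Talagrand \cite{T95,T98}. They require a decomposition of $X$ into independent frequency bands, together with extra smoothness of the covariance. Hakiki, Lee and Xiao \cite{HLX} recently treated regularly varying variance functions for fields with stationary increments. Their sharp result assumes a form of \emph{strong local nondeterminism} (SLND). In its standard form, SLND asks that
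\begin{equation}\label{LND}
 \Var(X_1(t)\,|\,X_1(t_1),\dots,X_1(t_n))\ge c\min_{1\le i\le n}\sigma^2(t,t_i)
\end{equation}
for all $n$ and all $t,t_1,\dots,t_n\in I$, with $c>0$ independent of $n$. None of these structures follows from \eqref{C1} and \eqref{C2}; see Section \ref{s:SLND}.

For a different problem, that of exact moduli of continuity, Lee and Zhang \cite{LZ} showed that SLND and spectral representations can be replaced by correlation bounds for increments. We state our criterion for polarity as a bound of their type, and we remove all the additional hypotheses.

\begin{theorem}\label{th:polar}
Suppose that \eqref{C1} holds and that $H_j<1$ for at least one $j$.
\begin{enumerate}[$(i)$]
\item If $d=Q$, then every point $z\ne0$ is polar.
\item If $d\ge Q$ and \eqref{C2} holds, then every Borel set of $\sigma$-finite $\cH^{d-Q}$-measure is polar. In particular, all points are polar when $d=Q$.
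\end{enumerate}
\end{theorem}

For $d>Q$, part (ii) also improves on \eqref{BLX}, which gives polarity only when $\cH^{d-Q}(F)=0$.

The next result identifies the exact condition for polarity, with an arbitrary parameter set $I$. Points at $\sigma$-distance zero are identified. A metric space is \emph{doubling} if every ball can be covered by a bounded number of balls of half the radius. It is \emph{purely $d$-unrectifiable} if every Lipschitz image in it of a subset of $\R^d$ is $\cH^d$-null. Given a measure $\mu$, the \emph{upper density} of a set $A$ at $t$ is $\limsup_{r\to0^+}r^{-d}\mu(A\cap B(t,r))$.

\begin{theorem}\label{th:crit}
Suppose that $(I,\sigma)$ is compact and doubling, and that its $d$-dimensional Hausdorff measure $\mu$ is finite. The following are equivalent.
\begin{enumerate}[$(a)$]
\item For $\mu$-a.e.\ $t$ and all $Z_1,\dots,Z_d$ in the Gaussian space of $X_1$, there is $C_0>0$ such that the set of $s$ with
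\begin{equation}\label{corr}
 \Var(X_1(s)-X_1(t)\,|\,Z_1,\dots,Z_d)\ge C_0\Var(X_1(s)-X_1(t))
\end{equation}
has positive upper density at $t$.
\item $(I,\sigma)$ is purely $d$-unrectifiable.
\item The occupation measure $\mu\circ X^{-1}$ is a.s.\ singular.
\item The range $X(I)$ has Lebesgue measure zero a.s.
\item Every point $z\neq0$ is polar.
\item Some point $z\ne0$ is polar.
\end{enumerate}
\end{theorem}

\begin{remark}
If $d=1$ and $Z_1$ is another increment at $t$, then \eqref{corr} is the pairwise correlation bound of \cite[Theorem 1.2]{LZ}. As there, it is needed only along a sequence of scales. The origin cannot be included in $(e)$; see Example \ref{ex:origin}. Fields for which $\mu$ is not $\sigma$-finite, such as those in \cite{HLX} with a divergent logarithmic factor, are not covered.
\end{remark}

Both theorems follow from Theorems \ref{th:BF} and \ref{th:range} below, which concern Gaussian projections of subsets of Hilbert space. In finite dimensions these reduce to the Besicovitch--Federer projection theorem \cite{Besicovitch,Federer}. De Pauw \cite{DePauw} and Bate, Cs\"ornyei and Wilson \cite{BCW} showed that the projection theorem fails for continuous linear functionals in infinite dimensions. We show that it holds for the measurable linear maps given by white noise. Other extensions are due to Bate \cite{Bate}, for Baire-typical Lipschitz maps on metric spaces, and to Tasso \cite{Tasso}, for general measures with atomic slices.

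Two ideas in the proof have parallels in \cite{LZ}. The first is to model increments whose correlations stay away from $1$ by a common part plus one independent Gaussian variable per scale. In \cite{LZ} this model is reached through Slepian's lemma. Sojourn events are not monotone, so we resample the independent variables instead, and show that each scale adds a fixed amount to the occupation density. The second idea is to linearize the increments by an approximate derivative when they are too strongly correlated for the first to apply. We combine these with two covering arguments from the classical proof of the projection theorem \cite[\S3.3]{Federer}, \cite[Chapters 15 and 18]{Mattila}.

As an application, consider the system of wave equations
\begin{equation}\label{SWE}
 \partial_t^2u_j(t,x)=\Delta u_j(t,x)+\dot W_j(t,x),\qquad t>0,\ x\in\R^k,\ 1\le j\le d,
\end{equation}
with zero initial data. The $\dot W_j$ are independent centered Gaussian noises with covariance $\delta(t-s)|x-y|^{-\beta}$, where $0<\beta<\min\{2,k\}$. Dalang and Sanz-Sol\'e \cite{DS} found the critical dimension and posed polarity of points in that dimension as an open problem. It was solved in \cite{DMX} for $\beta\ge1$. We obtain it for all $\beta$.

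\begin{theorem}\label{th:SWE}
Let $Q=2(k+1)/(2-\beta)$. If $d\ge Q$, then every Borel set of $\sigma$-finite $\cH^{d-Q}$-measure is polar for $\{u(t,x)\}_{t>0,x\in\R^k}$. Points are polar if and only if $d\ge Q$.
\end{theorem}

To our knowledge the critical cases with $\beta<1$, for instance $k=3$, $\beta=2/5$, $d=5$, are new.

Section \ref{s:general} states the general results, and Section \ref{s:SLND} compares our hypotheses with earlier ones. Section \ref{s:pre} collects the deterministic tools. The general results are proved in Section \ref{s:pf:general}, and Theorems \ref{th:polar} and \ref{th:crit} in Section \ref{s:pf:main}. Sections \ref{s:SWE} and \ref{s:double} treat the wave equation and double points.

We use the following notation. Balls $B(x,r)$ are open, and $3B$ is the ball concentric with $B$ of three times the radius. On $\R^d$, $|\cdot|$ is the Euclidean norm, $\cL^d$ is Lebesgue measure and $\gamma$ is the standard Gaussian measure. The measure $\cH^a$ is defined from the sums $\sum_k(\diam S_k)^a$, with no normalizing constant. We write $f\lesssim g$ if $f\le Cg$ for a constant $C$, and $f\asymp g$ if $f\lesssim g\lesssim f$.

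\section{General results}\label{s:general}

Let $\HH=\R^d\oplus\ell^2$, with norm $\|\cdot\|$ and elements $x=(x_0,x_1,x_2,\dots)$, where $x_0\in\R^d$. On $\Omega=(\R^d)^{\N}$, equipped with $\P=\gamma^{\otimes\N}$, define
\[
 Y(x)=Y(x,\omega)=x_0+\sum_{i\ge1}x_i\omega_i .
\]
The set $D_\omega$ of $x$ for which the series converges is a linear subspace, on which $Y(\cdot,\omega)$ is linear. We set $|Y(x,\omega)|=\infty$ for $x\notin D_\omega$. Each fixed $x$ lies in $D_\omega$ a.s., and
\begin{equation}\label{moment}
 \E|Y(x)|^2\le d\|x\|^2 .
\end{equation}

Let $T\subset\HH$ be a Borel set with $\cH^d(T)<\infty$, and let $\mu$ be the restriction of $\cH^d$ to $T$. By Fubini's theorem, $\mu(T\setminus D_\omega)=0$ a.s., so the occupation measure $\mu\circ Y^{-1}$ is well defined. A conditional variance is a squared distance to a subspace, so the correlation bound \eqref{corr} takes the following form.

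\begin{assumption}\label{a:corr}
For $\mu$-a.e.\ $x$ and every linear subspace $V\subset\HH$ with $\dim V\le d$, there is $\eps>0$ such that the set
\[
 A(x,V,\eps)=\{y:\dist(y-x,V)\ge\eps\|y-x\|\}
\]
has positive upper density at $x$.
\end{assumption}

\begin{theorem}\label{th:BF}
The following are equivalent: $(a)$ Assumption \ref{a:corr} holds; $(b)$ $T$ is purely $d$-unrectifiable; $(c)$ $\mu\circ Y^{-1}$ is a.s.\ singular with respect to $\cL^d$. If they fail, then $\mu\circ Y^{-1}$ a.s.\ has a nonzero absolutely continuous part.
\end{theorem}

Here $Y$ need not be continuous, or even bounded, on $T$. To pass from the occupation measure to the range we add one condition.

\begin{assumption}\label{a:doubling}
$T_0\subset\HH$ is compact and doubling.
\end{assumption}

By Dudley's theorem, $Y$ then has a continuous version on $T_0$, which we denote by $\tilde Y$.

\begin{theorem}\label{th:range}
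Under Assumption \ref{a:doubling}, let $T\subset T_0$ be a Borel set of $\sigma$-finite $\cH^d$-measure. If $T$ is purely $d$-unrectifiable, then $\cL^d(\tilde Y(T))=0$ a.s. Otherwise $\cL^d(\tilde Y(T))>0$ a.s.
\end{theorem}

\section{Comparison with SLND}\label{s:SLND}

Earlier proofs of critical polarity rely on new randomness appearing at small scales. Conditions \eqref{C1} and \eqref{C2} do not provide any.

\begin{proposition}
Suppose that all $H_j<1$. There is a field satisfying \eqref{C1} and \eqref{C2} whose Gaussian space is finite-dimensional. It satisfies neither SLND nor Assumption 2.1 of \cite{DMX} with the exponents $H_j$.
\end{proposition}

\begin{proof}
Assouad's theorem \cite{Assouad}, applied in each coordinate, gives a bi-Lipschitz embedding $f:(I,\rho)\to\R^m$ for some $m$. Let $X_1(t)=\zeta_0+\sum_{k=1}^mf_k(t)\zeta_k$, where the $\zeta_k$ are i.i.d.\ standard normal. Then \eqref{C1} holds. Lagrange's identity gives
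\[
 \Var(X_1(t)\,|\,X_1(s))\ge\frac{|f(t)-f(s)|^2}{1+|f(s)|^2},
\]
which implies \eqref{C2}. Finitely many values determine the field, so SLND fails. The assumption in \cite{DMX} places each increment, up to a small relative error, in a frequency band determined by its scale, and disjoint bands are independent. It would therefore give arbitrarily many increments with arbitrarily small pairwise correlations. This is impossible in a finite-dimensional space.
\end{proof}

For this field, Theorem \ref{th:polar}(i) is a statement about random projections of $f(I)\subset\R^m$. This is why the projection theorem enters the problem.

\begin{example}\label{ex:origin}
Let $I\subset[0,1]^2$ be the set of points whose coordinates have base $4$ digits in $\{0,3\}$. This is the four-corner Cantor set, which has finite length and is purely $1$-unrectifiable. Take $d=1$ and
\[
 X(t)=(1+t^2)\big(\zeta_1+(t^1+2t^2)\zeta_2\big),\qquad t=(t^1,t^2)\in I,
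\]
where superscripts denote coordinates. Then $\sigma(t,s)\asymp|t-s|$, so every $z\ne0$ is polar by Theorem \ref{th:crit}. But $t^1+2t^2$ takes all values in $[0,3]$, so $X$ hits $0$ whenever $-\zeta_1/\zeta_2\in[0,3]$.
\end{example}

\section{Preliminaries}\label{s:pre}

In this section and in Sections \ref{ss:dec}--\ref{ss:BF}, $T\subset\HH$ is Borel, $\cH^d(T)<\infty$, and $\mu$ is the restriction of $\cH^d$ to $T$. We recall three facts that hold in every complete separable metric space. For (i) and (ii) see \cite[2.10.19]{Federer}. For (iii) see \cite{Kirchheim} or \cite[Lemma 4.1]{AK}.

\begin{lemma}\label{lem:GMT}
\begin{enumerate}[$(i)$]
\item $0<\limsup_{r\to0^+}r^{-d}\mu(B(x,r))<\infty$ for $\mu$-a.e.\ $x$.
\item If $A$ is Borel, then $\mu(B(x,r)\setminus A)=o(r^d)$ as $r\to0^+$ for $\mu$-a.e.\ $x\in A$.
\item A Borel set that is not purely $d$-unrectifiable contains a bi-Lipschitz image of a compact set $K\subset\R^d$ with $\cL^d(K)>0$.
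\end{enumerate}
\end{lemma}

We also use the $5r$-covering lemma. It states that every family of balls in $\R^d$ with bounded radii has a countable disjoint subfamily whose fivefold enlargements cover the union of the family.

The next lemma describes what happens when a single Gaussian variable is varied. Part (ii) is a quantitative form of the density argument in \cite[Chapter 18]{Mattila}.

\begin{lemma}\label{lem:shear}
Let $\kappa$ be a finite Borel measure on $\R^d\times\R$ and let $M>0$. Define
\begin{align*}
 U&=\big\{v\in\R^d:\kappa\{(z,a):|z+av|<\eps\}\le M\eps^d\ \text{ for all }\eps>0\big\},\\
 \lambda_r(A)&=r^{-d}\kappa\{(z,a):0<|a|\le r,\ -z/a\in A\},\qquad r>0 .
\end{align*}
\begin{enumerate}[$(i)$]
\item The restriction of $\lambda_r$ to $U$ is absolutely continuous.
\item If a ball $B$ meets $U$, then $\lambda_r(B\setminus U)\le C_dM\cL^d(3B\setminus U)$, where $C_d$ depends only on $d$.
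\item For every ball $B$, $\lambda_r(B\cap U)\to0$ as $r\to0^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $U$ is closed, by Fatou's lemma. If $0<|a|\le r$ and $-z/a\in B(v,\eta)$, then $|z+av|<\eta r$. Hence
\begin{equation}\label{growth}
 \lambda_r(B(v,\eta))\le M\eta^d\qquad\forall v\in U,\ \eta>0 .
\end{equation}
A Lebesgue null subset of $U$ can be covered by balls centered in $U$ of arbitrarily small total volume. So \eqref{growth} implies (i).

For $v\in B\setminus U$ let $\delta(v)=\dist(v,U)$. Since $B$ meets $U$, we have $B(v,\delta(v))\subset3B\setminus U$. Select disjoint balls $B(v_k,\delta(v_k))$ whose fivefold enlargements cover $B\setminus U$. Each enlargement lies in a ball of radius $6\delta(v_k)$ centered in $U$. By \eqref{growth}, $\lambda_r(B\setminus U)\le6^dM\sum_k\delta(v_k)^d$, and (ii) follows.

For $j\ge0$ let
\[
 \lambda^j(A)=2^{jd}\kappa\{(z,a):2^{-j-1}<|a|\le2^{-j},\ -z/a\in A\},
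\]
and let $p_j$ be the density of the absolutely continuous part of $\lambda^j$. The ranges of $a$ are disjoint, so for $v\in U$ and $\eps>0$,
\[
 \sum_{j\ge0}\frac{\lambda^j(B(v,2^j\eps))}{(2^j\eps)^d}\le\eps^{-d}\kappa\{|z+av|<\eps\}\le M .
\]
Let $\eps\to0^+$. Lebesgue's differentiation theorem and Fatou's lemma give $\sum_jp_j\lesssim M$ a.e.\ on $U$. Since $\lambda^j\le\lambda_{2^{-j}}$, part (i) gives $\lambda^j(B\cap U)=\int_{B\cap U}p_j\,\d\cL^d$. These numbers are therefore summable in $j$. For $2^{-n-1}<r\le2^{-n}$ we have $\lambda_r(B\cap U)\le2^d\sum_{j\ge n}\lambda^j(B\cap U)$, which proves (iii).
\end{proof}

The following lemma adapts the two-cone argument of \cite[3.3.6]{Federer} and \cite[Lemma 15.14]{Mattila} to maps that are only measurable. Here and below, the limits and suprema that define densities can be taken over rational parameters, by monotonicity. They are thus Borel functions of the remaining variables.

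\begin{lemma}\label{lem:cone}
Let $f$ be an $\R^d$-valued Borel map defined $\mu$-a.e., and let $u$ be a $1$-Lipschitz map from $\HH$ to a Hilbert space. Put
\[
 C(x,\eta,r)=\{y:\|u(y)-u(x)\|\le r,\ |f(y)-f(x)|<\eta\|u(y)-u(x)\|\}.
\]
Let $A$ be a Borel set such that, for $\mu$-a.e.\ $x\in A$,
\begin{gather}
 \limsup_{r\to0^+}r^{-d}\mu\{y\in B(x,r):|f(y)-f(x)|\le Rr\}>0\quad\text{for some }R=R(x),\label{cone1}\\
 \lim_{\eta\to0^+}\limsup_{r\to0^+}(\eta r)^{-d}\mu(C(x,\eta,r))=0 .\label{cone2}
\end{gather}
Then, up to a $\mu$-null set, $A$ is a countable union of compact sets $K\subset T$ such that $f$ is continuous on $K$ and
\[
 \|u(y)-u(x)\|\le L_K|f(y)-f(x)|\qquad\forall x,y\in K
\]
for some $L_K<\infty$.
\end{lemma}

\begin{proof}
The hypotheses pass to subsets of $A$. By exhaustion, it is enough to find one such $K$ of positive measure when $A\subset T$ and $\mu(A)>0$.

After shrinking $A$, there are $R,c>0$ such that the upper limit in \eqref{cone1} exceeds $2c$ for all $x\in A$. Set $\theta=\frac12c\,(40(R+1))^{-d}$. After shrinking $A$ again, there are $\eta\in(0,1)$ and $r_0>0$ such that
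\begin{equation}\label{cone3}
 \mu(C(x,\eta,r))\le\theta(\eta r)^d\qquad\forall x\in A,\ r\le r_0 .
\end{equation}
By Lemma \ref{lem:GMT}(ii) and Lusin's theorem, we can find $\bar x\in A$, $r\le r_0/4$ and a compact set $S\subset A\cap B(\bar x,r)$ such that $\mu(S)>cr^d$, $f$ is continuous on $S$, and $|f-f(\bar x)|\le Rr$ on $S$. For $x\in S$ define
\[
 \tau(x)=\sup\big\{\|u(y)-u(x)\|:y\in S,\ |f(y)-f(x)|<\tfrac\eta4\|u(y)-u(x)\|\big\}\le2r,
\]
with $\sup\varnothing=0$. The set $K=\{x\in S:\tau(x)=0\}$ is compact and has the required property with $L_K=4/\eta$. It remains to show that $\mu(S\setminus K)\le cr^d$.

Let $x\in S\setminus K$ and $\tau=\tau(x)$. Choose $x^*\in S$ with
\[
 3\tau/4<\|u(x^*)-u(x)\|\le\tau,\qquad|f(x^*)-f(x)|<\eta\tau/4 .
\]
Suppose that $y\in S$ and $|f(y)-f(x)|<\eta\tau/4$. Then $\|u(y)-u(x)\|\le\tau$ by the definition of $\tau$. If $\|u(y)-u(x)\|\ge\tau/4$, then $y\in C(x,\eta,2\tau)$. If not, then $\tau/2<\|u(y)-u(x^*)\|\le2\tau$ and $|f(y)-f(x^*)|<\eta\tau/2$, so $y\in C(x^*,\eta,2\tau)$. By \eqref{cone3},
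\[
 \mu\{y\in S:|f(y)-f(x)|<\eta\tau(x)/4\}\le2\theta(2\eta\tau(x))^d .
\]
Apply the $5r$-covering lemma to the balls $B(f(x),\eta\tau(x)/20)$, $x\in S\setminus K$. They all lie in $B(f(\bar x),(R+1)r)$. Summing over the selected disjoint balls, we get
\[
 \mu(S\setminus K)\le2\theta\,40^d\sum_k(\eta\tau(x^k)/20)^d\le2\theta\,40^d(R+1)^dr^d=cr^d .\qedhere
\]
\end{proof}

\section{Proofs of general results}\label{s:pf:general}

For $x\in T$ and $M\in\N$, consider the events
\[
 \cE(x,M)=\big\{\mu\{y:|Y(y-x)|<\eps\}\le M\eps^d\ \text{ for all }\eps>0\big\},\qquad\cE(x)=\bigcup_M\cE(x,M).
\]
Thus $\cE(x)$ is the event that the occupation measure has finite upper density at $Y(x)$. Let
\[
 G=\{x\in T:\P(\cE(x))>0\}.
\]
The main task is to show that the correlation bound fails at almost every point of the Borel set $G$.

For a unit vector $g\in\ell^2\subset\HH$ and $v\in\R^d$, write $\omega+gv=(\omega_i+g_iv)_{i\ge1}$. Then $D_{\omega+gv}=D_\omega$, and on this subspace
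\begin{equation}\label{shift}
 Y(w,\omega+gv)=Y(w,\omega)+\langle g,w\rangle v .
\end{equation}
The vector $\xi=Y(g)$ has law $\gamma$ and is independent of $\omega^g=\omega-g\xi$. Given $x$, $M$ and $g$, we apply Lemma \ref{lem:shear} to the image $\kappa$ of $\mu$ under
\[
 y\mapsto\big(Y(y-x,\omega^g),\langle g,y-x\rangle\big).
\]
The resulting $U$ and $\lambda_r$ depend only on $\omega^g$. By \eqref{shift},
\begin{equation}\label{U}
 U=\{v:\omega^g+gv\in\cE(x,M)\},\qquad\text{and}\qquad\cE(x,M)=\{\xi\in U\}\quad\text{a.s.}
\end{equation}

\subsection{Decorrelation and localization}\label{ss:dec}

The first proposition takes the place of SLND. It asks only for one new Gaussian variable at each of infinitely many scales, correlated with a fixed amount of the increments at that scale.

\begin{proposition}\label{prop:dec}
Let $x\in T$, $\delta>0$ and $r_n>0$, and let $g_n\in\ell^2$ be unit vectors that converge weakly to $0$. Suppose that
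\[
 S_n=\{y\in B(x,r_n):|\langle g_n,y-x\rangle|\ge\delta r_n\}
\]
satisfies $\mu(S_n)\ge\delta r_n^d$ for all $n$. Then $\P(\cE(x))=0$.
\end{proposition}

\begin{proof}
If $r_n$ were bounded below along a subsequence, dominated convergence would give $\mu(S_n)\to0$ along it, contrary to the hypothesis. So $r_n\to0$. Passing to a subsequence with $r_{n+1}\le\delta r_n$, we may assume that the $S_n$ are disjoint.

Suppose that $\cE=\cE(x,M)$ has probability $p>0$ for some $M$. Write $\xi_n,\omega^n,U_n$ for the objects $\xi,\omega^g,U$ associated with $g=g_n$. Let $\nu_n$ be the image of $r_n^{-d}\mu|_{S_n}$ under
\[
 v_n(y)=-Y(y-x,\omega^n)/\langle g_n,y-x\rangle .
\]
It is dominated by the corresponding measure $\lambda_{r_n}$, and its total mass is a.s.\ the constant $r_n^{-d}\mu(S_n)\ge\delta$. By \eqref{moment}, $\E|v_n(y)|^2\le d/\delta^2$ for $y\in S_n$. By Markov's inequality, the probability that more than half the mass of $\nu_n$ lies outside $B=B(0,R)$ is at most $2d/(\delta R)^2$. Fix $R$ so large that
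\begin{equation}\label{dec1}
 \P\{\nu_n(B)<\delta/2\}\le p/4\qquad\forall n .
\end{equation}

Next we resample $\xi_n$. Let $\zeta$ have law $\gamma$ and be independent of $\omega$, and set $\hat\omega^n=\omega^n+g_n\zeta$. Then $\hat\omega^n$ has law $\P$. For each $i$, $\hat\omega^n_i-\omega_i=g_{n,i}(\zeta-\xi_n)\to0$ in probability. Approximating ${\bf 1}_\cE$ in $L^1(\P)$ by bounded Lipschitz functions of finitely many coordinates, we obtain $\P\{\omega\in\cE,\ \hat\omega^n\notin\cE\}\to0$. By \eqref{U}, this probability equals $\E[{\bf 1}_\cE\,\gamma(\R^d\setminus U_n)]$. The density of $\gamma$ is bounded below on $3B$, so
\[
 \E\big[{\bf 1}_\cE\,\cL^d(3B\setminus U_n)\big]\to0 .
\]
Fix $\theta>0$ with $\theta<\cL^d(B)$ and $C_dM\theta\le\delta/4$. For large $n$, the event $\{\cL^d(3B\setminus U_n)\le\theta\}$ has probability at least $3p/4$. On this event $B$ meets $U_n$, and Lemma \ref{lem:shear}(ii) gives $\nu_n(B\setminus U_n)\le\delta/4$. Together with \eqref{dec1}, this shows that
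\begin{equation}\label{dec2}
 \E\,\nu_n(B\cap U_n)\ge p\delta/8\qquad\text{for all large }n .
\end{equation}

If $y\in S_n$ and $|v-v_n(y)|<\eps/r_n$, then $|Y(y-x,\omega^n+g_nv)|<\eps$ by \eqref{shift}. Integrating first over $\xi_n$, we get
\begin{align*}
 J_n(\eps)&:=\eps^{-d}\,\E\big[{\bf 1}_\cE\,\mu\{y\in S_n:|Y(y-x)|<\eps\}\big]\\
 &\ \ge\E\int_{B\cap U_n}\frac{\nu_n(B(v,\eps/r_n))}{(\eps/r_n)^d}\,\gamma(\d v).
\end{align*}
By Fatou's lemma, Lebesgue's differentiation theorem and Lemma \ref{lem:shear}(i),
\[
 \liminf_{\eps\to0^+}J_n(\eps)\ge c\,\E\,\nu_n(B\cap U_n),
\]
where $c>0$ depends only on $d$ and $R$. By \eqref{dec2}, $\sum_nJ_n(\eps)\to\infty$ as $\eps\to0^+$. But the $S_n$ are disjoint, so $\sum_nJ_n(\eps)\le M$ by the definition of $\cE$. This is a contradiction.
\end{proof}

Let $\Pi_m$ be the orthogonal projection of $\HH$ onto the coordinates with index $i>m$. We now show that, near a typical point of $G$, the increments localize on finitely many coordinates.

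\begin{proposition}\label{prop:loc}
For $\mu$-a.e.\ $x\in G$,
\begin{equation}\label{loc}
 \lim_{m\to\infty}\limsup_{r\to0^+}r^{-d-1}\int_{B(x,r)}\|\Pi_m(y-x)\|\,\mu(\d y)=0 .
\end{equation}
\end{proposition}

\begin{proof}
Let
\[
 \beta_m(x)=\sup_{r>0}\sup_g\ r^{-d-1}\int_{B(x,r)}|\langle g,y-x\rangle|\,\mu(\d y),
\]
where $g$ runs over the unit vectors in the range of $\Pi_m$. This function is lower semicontinuous in $x$ and non-increasing in $m$.

By Lemma \ref{lem:GMT}(i), $D=\sup_{r>0}r^{-d}\mu(B(x,r))$ is finite for $\mu$-a.e.\ $x\in G$. For such $x$ we claim that $\beta_m(x)\to0$. If not, there are $c>0$, radii $r_m$ and unit vectors $g_m=\Pi_mg_m$ for which the expression under the suprema exceeds $c$. Put $\delta=c/(D+1)$ and define $S_m$ as in Proposition \ref{prop:dec}. Then $c\le D\delta+r_m^{-d}\mu(S_m)$, so $\mu(S_m)\ge\delta r_m^d$. Since $g_m\to0$ weakly, Proposition \ref{prop:dec} contradicts $x\in G$. This proves the claim.

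It remains to pass from single directions to the norm. Fix $\eps>0$ and $m$, and let $A=\{\beta_m\le\eps\}$. Let $x\in A$, and suppose that $S=A\cap B(x,r)$ has positive measure. Let $b$ be the barycenter of $\mu|_S$. Every $y\in S$ satisfies $S\subset B(y,2r)$, and therefore
\[
 \mu(S)\|\Pi_m(y-b)\|=\sup_g\int_S\langle g,y-y'\rangle\,\mu(\d y')\le\eps(2r)^{d+1}.
\]
This applies in particular to $y=x$. By the triangle inequality,
\[
 \int_S\|\Pi_m(y-x)\|\,\mu(\d y)\le2^{d+2}\eps r^{d+1}.
\]
By Lemma \ref{lem:GMT}(ii), the integral over $B(x,r)\setminus A$ is $o(r^{d+1})$ for $\mu$-a.e.\ $x\in A$. As $m$ varies, the sets $A$ cover almost all of $G$. So the monotone limit in \eqref{loc} is at most $2^{d+2}\eps$ a.e.\ on $G$. Let $\eps\to0$ along a sequence.
\end{proof}

\subsection{Linearization}

Where the occupation density is finite, each coordinate of the parameter is approximately a linear function of the value of the field.

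\begin{proposition}\label{prop:lin}
For $\mu$-a.e.\ $x$, the following holds a.s.\ on $\cE(x)$. For each $i\ge1$ there is $b_i\in\R^d$ such that, for every $\delta>0$,
\begin{equation}\label{lin}
 \mu\big\{y\in B(x,r):|y_i-x_i-b_i\cdot Y(y-x)|>\delta|Y(y-x)|\big\}=o(r^d).
\end{equation}
\end{proposition}

\begin{proof}
Fix $i$. We check the hypotheses of Lemma \ref{lem:cone} for $f=Y$ and $u(y)=y_i$, first at a fixed $x$ that satisfies Lemma \ref{lem:GMT}(i).

Choose $r_n\to0$ with $\mu(B(x,r_n))\gtrsim r_n^d$. By \eqref{moment}, the $\mu$-average of $|Y(y-x)|^2/r_n^2$ over $B(x,r_n)$ has expectation at most $d$. By Fatou's lemma, the lower limit of these averages is a.s.\ finite. Chebyshev's inequality then gives \eqref{cone1} a.s.

Now take $g$ to be the $i$-th coordinate vector. By \eqref{U} and independence, a.s.\ on $\cE(x,M)$ the point $\xi$ lies in $U$ and is a Lebesgue density point of $U$. By \eqref{shift}, $r^{-d}\mu(C(x,\eta,r))=\lambda_r(B(\xi,\eta))$. Lemma \ref{lem:shear}(ii) and (iii) give
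\[
 \limsup_{r\to0^+}(\eta r)^{-d}\mu(C(x,\eta,r))\le C_dM\eta^{-d}\cL^d(B(\xi,3\eta)\setminus U).
\]
The right side tends to $0$ with $\eta$. So \eqref{cone2} holds a.s.\ on $\cE(x)$.

By Fubini's theorem, for almost every $\omega$, Lemma \ref{lem:cone} applies to
\[
 A=\{x\in T\cap D_\omega:\omega\in\cE(x)\}.
\]
Fix such an $\omega$ and one of the resulting compact sets $K$. By McShane's extension theorem there is a Lipschitz function $\varphi:\R^d\to\R$ with $y_i=\varphi(Y(y))$ on $K$. If $x\in A$ and $\omega\in\cE(x,M)$, then every ball $B(Y(x),\eps)$ has occupation measure at most $M\eps^d$. As in Lemma \ref{lem:shear}(i), it follows that the image of $\mu|_A$ under $Y$ is absolutely continuous. By Rademacher's theorem, $\varphi$ is differentiable at $Y(x)$ for $\mu$-a.e.\ $x\in K$. Put $b_i=\nabla\varphi(Y(x))$. Since $Y$ is continuous on $K$, the set in \eqref{lin} misses $K$ for small $r$. Lemma \ref{lem:GMT}(ii) now gives \eqref{lin} for $\mu$-a.e.\ $x\in K$, and hence for $\mu$-a.e.\ $x\in A$.

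The set of $(x,\omega)$ for which some $b_i$ satisfies \eqref{lin} for all $\delta$ is a projection of a Borel set. It is therefore universally measurable, and a second use of Fubini's theorem finishes the proof.
\end{proof}

The vectors $b_i$ are random. Combined with localization, they give a deterministic conclusion.

\begin{proposition}\label{prop:tangent}
For $\mu$-a.e.\ $x\in G$ there is a subspace $V\subset\HH$ with $\dim V\le d$ such that $A(x,V,\eps)$ has zero upper density at $x$ for every $\eps>0$.
\end{proposition}

\begin{proof}
Fix $x\in G$ at which Lemma \ref{lem:GMT}(i) and Propositions \ref{prop:loc} and \ref{prop:lin} hold. Let $\mu_r$ be the image of $r^{-d}\mu|_{B(x,r)}$ under $y\mapsto(y-x)/r$. Let $V$ be the linear span of
\[
 \Sigma=\Big\{w\in\HH:\limsup_{r\to0^+}\mu_r(B(w,\delta))>0\ \text{ for all }\delta>0\Big\}.
\]

We first show that, for each fixed $w\in\Sigma$, a.s.\ on $\cE(x)$,
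\begin{equation}\label{identity}
 w_i=b_i\cdot Y(w)\qquad\forall i\ge1 .
\end{equation}
For each $k$ choose deterministic radii $r_{k,n}\to0$ along which $\mu_{r_{k,n}}(B(w,2^{-k}))$ is bounded away from zero. Let $Z_k$ be the lower limit, as $n\to\infty$, of the $\mu_{r_{k,n}}$-average of $|Y(w'-w)|^2$ over $w'\in B(w,2^{-k})$. By \eqref{moment} and Fatou's lemma, $\E Z_k\le d4^{-k}$. Hence $Z_k\to0$ a.s.

Fix $\omega$ such that $Z_k\to0$, $w\in D_\omega$ and \eqref{lin} holds, and fix $i$. For each large $k$ and infinitely many $n$, the inequality $|Y(w'-w)|^2\le2(Z_k+4^{-k})$ holds on at least half of the $\mu_{r_{k,n}}$-mass of $B(w,2^{-k})$. By \eqref{lin}, one of these points, say $w^k$, also satisfies
\[
 |w^k_i-b_i\cdot Y(w^k)|\le2^{-k}|Y(w^k)| .
\]
As $k\to\infty$ we have $w^k\to w$ and $Y(w^k)\to Y(w)$. This proves \eqref{identity}. The exceptional null set does not depend on the choice of the $b_i$.

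Suppose that $\Sigma$ contains $d+1$ linearly independent vectors. Since $\P(\cE(x))>0$, there is an $\omega$ for which they all lie in $D_\omega$ and satisfy \eqref{identity}. Some nonzero linear combination $w$ of them has $Y(w,\omega)=0$. By \eqref{identity} and linearity, $w_i=0$ for all $i\ge1$. Then $w_0=Y(w,\omega)=0$ as well, a contradiction. So $\dim V\le d$.

Next let $F_\eps=\{w:\dist(w,V)\ge\eps\}$. We claim that $\mu_r(F_\eps)\to0$ as $r\to0^+$. Suppose instead that $\mu_{r_n}(F_\eps)\ge c>0$ with $r_n\to0$. The measures $\mu_{r_n}$ have bounded mass and live on the unit ball. By \eqref{loc}, and dominated convergence for each fixed $n$,
\[
 \lim_{m\to\infty}\sup_n\int\|\Pi_mw\|\,\mu_{r_n}(\d w)=0 .
\]
For any sequence $(m_k)$, the set $\{w:\|w\|\le1,\ \|\Pi_{m_k}w\|\le2^{-k}\ \forall k\}$ is compact. So Markov's inequality shows that $(\mu_{r_n})$ is tight. A subsequential weak limit gives mass at least $c$ to the closed set $F_\eps$, so its support contains a point $w\in F_\eps$. By the portmanteau theorem, $w\in\Sigma\subset V$. This contradiction proves the claim.

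Finally, splitting $B(x,r)$ into dyadic annuli gives
\[
 r^{-d}\mu\big(A(x,V,\eps)\cap B(x,r)\big)\le\sum_{j\ge0}2^{-jd}\mu_{2^{-j}r}(F_{\eps/2})\to0\qquad\text{as }r\to0^+.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{th:BF}}\label{ss:BF}

$(a)\Rightarrow(c)$. By Proposition \ref{prop:tangent}, Assumption \ref{a:corr} forces $\mu(G)=0$. By Fubini's theorem, the measure $\nu=\mu\circ Y^{-1}$ is then a.s.\ carried by
\[
 \Big\{z\in\R^d:\sup_{\eps>0}\eps^{-d}\nu(B(z,\eps))=\infty\Big\}.
\]
This set is Lebesgue null by the Hardy--Littlewood maximal inequality.

$(b)\Rightarrow(a)$. Consider the countably many linear maps $\Lambda:\HH\to\R^d$ that involve finitely many coordinates and have rational coefficients. Suppose that the condition in Assumption \ref{a:corr} fails at $x$ for a subspace $V$. One of the maps $\Lambda$ is injective on $V$, say $|\Lambda v|\ge c\|v\|$ for $v\in V$. Then
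\[
 |\Lambda w|\ge c\|w\|-(c+\|\Lambda\|)\dist(w,V)\qquad\forall w\in\HH .
\]
Take $f=\Lambda$ and let $u$ be the identity. For $\eta\le c/2$, the last inequality gives $C(x,\eta,r)\subset A(x,V,\eps)$ with $\eps=c/(2c+2\|\Lambda\|)$. So \eqref{cone2} holds at $x$.

Thus, if $(a)$ fails, there is one $\Lambda$ for which \eqref{cone2} holds on a Borel set of positive measure. Condition \eqref{cone1} holds a.e.\ by Lemma \ref{lem:GMT}(i). Lemma \ref{lem:cone} gives $K\subset T$ with $\mu(K)>0$ on which $\Lambda$ has a Lipschitz inverse. Hence $(b)$ fails.

$(c)\Rightarrow(b)$, and the last assertion. Suppose that $(b)$ fails. By Lemma \ref{lem:GMT}(iii), there is a bi-Lipschitz map $\Gamma:K\to T$, where $K\subset\R^d$ is compact and $\cL^d(K)>0$. Extend it to a Lipschitz map $\R^d\to\HH$ by Kirszbraun's theorem. The extension is differentiable a.e., and its differential is injective at a.e.\ point of $K$. Let $B\supset K$ be a ball. The partial sums of the series for $Y\circ\Gamma$ are Cauchy in $L^2(\Omega;W^{1,2}(B;\R^d))$, because
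\[
 \int_B\Big(\|\Pi_m\Gamma\|^2+\sum_{j=1}^d\|\Pi_m\partial_j\Gamma\|^2\Big)\d\cL^d\to0 .
\]
So a.s.\ $Y\circ\Gamma\in W^{1,2}(B;\R^d)$, with weak derivatives $Y(\partial_j\Gamma)$.

The restriction of $Y$ to a fixed $d$-dimensional subspace $V\subset\HH$ is a.s.\ invertible. To see this, extend a basis of $V\cap\R^d$ to a basis of $V$. The map $Y$ fixes the first vectors. The others have linearly independent $\ell^2$-components, so their images have a joint density.

By Fubini's theorem, a.s.\ the Jacobian of $Y\circ\Gamma$ is nonzero a.e.\ on $K$. A Sobolev map agrees with a Lipschitz map outside a set of arbitrarily small measure \cite[\S6.6.3]{EG}. The area formula therefore shows that $Y\circ\Gamma$ maps $\cL^d|_K$ to an absolutely continuous measure. Since $\Gamma$ is bi-Lipschitz, $Y$ a.s.\ maps the nonzero measure $\mu|_{\Gamma(K)}$ to an absolutely continuous one. \qed

\subsection{Proof of Theorem \ref{th:range}}

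For any fixed finite measure on $T_0$, a.s.\ $\tilde Y=Y$ almost everywhere. So the second assertion follows from Theorem \ref{th:BF}, applied to the compact subset of $T$ given by Lemma \ref{lem:GMT}(iii).

Now let $T$ be purely $d$-unrectifiable. By the doubling property there are constants $C,q$ such that each $S\subset T_0$ is covered by $C(\diam S/\eps)^q$ balls of radius $\eps\le\diam S$. Dudley's bound and Borell's inequality \cite[Theorems 1.3.3 and 2.1.1]{AT} give
\begin{equation}\label{osc}
 \E\big[(\diam\tilde Y(S))^{2d}\big]\lesssim(\diam S)^{2d}\qquad\forall S\subset T_0 .
\end{equation}
It follows that a fixed $\cH^d$-null set a.s.\ has a Lebesgue null image. By inner regularity, we may thus assume that $T$ is compact and that $\mu=\cH^d|_T$ is finite.

We need the same property for random null sets. Choose covers $(S_{n,k})_k$ of $T$ by subsets of diameter at most $1/n$, with $\sum_k(\diam S_{n,k})^d\le\mu(T)+1/n$. Let
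\[
 Z_n=\sum_k\frac{(\diam\tilde Y(S_{n,k}))^{2d}}{(\diam S_{n,k})^d},
\]
where sets of diameter zero are omitted. By \eqref{osc} and Fatou's lemma, $\liminf_nZ_n<\infty$ a.s.

Let $K\subset T$ be compact with $\mu(K)=0$. For $n\ge1/\eps$, the sets $S_{n,k}$ that miss $K$ cover $\{x\in T:\dist(x,K)>\eps\}$. The measure of this set tends to $\mu(T)$ as $\eps\to0^+$. Hence
\[
 s_n:=\sum_{k:\,S_{n,k}\cap K\ne\varnothing}(\diam S_{n,k})^d\to0 .
\]
By the Cauchy--Schwarz inequality, $\cL^d(\tilde Y(K))\lesssim\sqrt{Z_ns_n}$. So on a single event of probability one, every compact $\mu$-null subset of $T$ has a Lebesgue null image.

By Theorem \ref{th:BF}, $\mu\circ\tilde Y^{-1}$ is a.s.\ carried by a Lebesgue null Borel set $A$. If $L\subset\tilde Y(T)\setminus A$ is compact, then $K=T\cap\tilde Y^{-1}(L)$ is compact and $\mu$-null, and $\tilde Y(K)=L$. Hence $\cL^d(L)=0$. By inner regularity, $\cL^d(\tilde Y(T))=0$. \qed

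\section{Proofs of Theorems \ref{th:polar} and \ref{th:crit}}\label{s:pf:main}

In both theorems $(I,\sigma)$ is compact and doubling. Choose an orthonormal basis of the Gaussian space of $X_1$, and let $h(t)\in\ell^2$ be the coefficient sequence of $X_1(t)$. Then $h$ is an isometry on $(I,\sigma)$, and $X$ has the law of $\tilde Y\circ h$. We give $I\times\R^d$ the metric $\sigma(t,s)+|z-z'|$.

To pass from the range to a prescribed target we condition on one value of the field, as in \cite{T98,DMX}.

\begin{lemma}\label{lem:reduce}
Let $t_0\in I$ with $h(t_0)\neq0$, and let $F\subset\R^d$ be a bounded Borel set. Suppose that either $F=\{z\}$ with $z\ne0$, or \eqref{C2} holds. Then there are a compact neighborhood $J$ of $t_0$ in $I$ and a bi-Lipschitz embedding $\Phi:J\times\overline F\to\HH$ such that
\begin{equation}\label{reduce}
 \P\{X(J)\cap F\ne\varnothing\}=\E\,\gamma\big(\tilde Y(\Phi(J\times F))\big).
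\end{equation}
In particular, $T_0=\Phi(J\times\overline F)$ satisfies Assumption \ref{a:doubling}.
\end{lemma}

\begin{proof}
Let $e=h(t_0)/\|h(t_0)\|$, $a(t)=\langle h(t),e\rangle$ and $J=\{t:a(t)\ge\|h(t_0)\|/2\}$. Define
\[
 \pi(t)=h(t)/a(t)-e,\qquad\Phi(t,z)=(-z/a(t),\pi(t))\in\R^d\oplus\ell^2 .
\]
The map $\Phi$ is Lipschitz on $J\times\overline F$. If $F=\{z\}$ with $z\neq0$, then $a(t)$ is a Lipschitz function of the first component of $\Phi$. Since $h=a(\pi+e)$, the inverse of $\Phi$ is Lipschitz. If \eqref{C2} holds, then
\[
 c_0\sigma^2(t,s)\le\Big\|h(t)-\frac{a(t)}{a(s)}h(s)\Big\|^2=a(t)^2\|\pi(t)-\pi(s)\|^2 .
\]
So $t$, and then $z$, are Lipschitz functions of $\Phi(t,z)$.

Let $\xi=X(t_0)/\|h(t_0)\|$ and $W(t)=X(t)/a(t)-\xi$. The vector $-\xi$ has law $\gamma$. It is independent of $W$ because $\pi(t)\perp e$. The field $W(t)-z/a(t)$ has the law of $\tilde Y\circ\Phi$, and it takes the value $-\xi$ at $(t,z)$ exactly when $X(t)=z$. This gives \eqref{reduce}.
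\end{proof}

\subsection{Proof of Theorem \ref{th:crit}}

Let $T=T_0=h(I)$. Projecting a subspace $V$ onto the closed span of $T$ does not increase $\dist(y-x,V)$ for $x,y\in T$. So $(a)$ is equivalent to Assumption \ref{a:corr}. Theorems \ref{th:BF} and \ref{th:range} now show that $(a)$--$(d)$ are equivalent.

Fix $z\ne0$. The map $h$ vanishes at no more than one point, and $X$ is a.s.\ zero there. The rest of $I$ is covered by countably many sets $J$ from Lemma \ref{lem:reduce}. By \eqref{reduce} and Theorem \ref{th:range}, $\P\{z\in X(J)\}=0$ if and only if $J$ is purely $d$-unrectifiable. Hence $z$ is polar if and only if $(b)$ holds. This gives the equivalence with $(e)$ and $(f)$. \qed

\subsection{Proof of Theorem \ref{th:polar}}

Let $d\ge Q$, and let $F$ be a bounded Borel set with $\cH^{d-Q}(F)<\infty$. We show that $I\times F$ has finite $\cH^d$-measure and is purely $d$-unrectifiable.

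There are covers of $F$ by balls with arbitrarily small radii $r_k$ for which $\sum_kr_k^{d-Q}$ stays bounded. By \eqref{C1}, $I$ is covered by $O(r_k^{-Q})$ balls of $\sigma$-radius $r_k$. Taking products gives $\cH^d(I\times F)<\infty$.

Suppose that $I\times F$ is not purely $d$-unrectifiable. By Lemma \ref{lem:GMT}(iii), there is a bi-Lipschitz map $\Gamma=(\Gamma_1,\dots,\Gamma_N,\Gamma_F):K\to I\times F$ with $K\subset\R^d$ compact and $\cL^d(K)>0$. Let $v\in K$ be a density point and let $n\in\N$. Every $v'\in K$ close enough to $v$ can be joined to $v$ by $n$ steps in $K$, each of length at most $2|v'-v|/n$. By \eqref{C1},
\[
 |\Gamma_j(v')-\Gamma_j(v)|^{H_j}\lesssim\big(n(|v'-v|/n)^{1/H_j}\big)^{H_j}=n^{H_j-1}|v'-v|,
\]
with a constant independent of $n$. If $H_j<1$, the left side is therefore $o(|v'-v|)$.

Let $\Gamma'$ consist of $\Gamma_F$ and the components $\Gamma_j$ with $H_j=1$. The number $m$ of these indices is less than $Q$. The map $\Gamma'$ is Lipschitz for the Euclidean metrics. Since $\Gamma$ is bi-Lipschitz, the estimate above gives $|\Gamma'(v')-\Gamma'(v)|\gtrsim|v'-v|$ for $v'\in K$ near $v$. So a Lipschitz extension of $\Gamma'$ has an injective differential a.e.\ on $K$, and the area formula gives $\cH^d(\Gamma'(K))>0$. But $\Gamma'(K)$ is a bounded subset of $\R^m\times F$. By the product covering used above, it has finite $\cH^{m+d-Q}$-measure. As $m+d-Q<d$, this is a contradiction.

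Part (i) now follows by taking $F$ to be a point and applying Theorem \ref{th:crit}. For (ii), it is enough to treat sets $F$ as above. Condition \eqref{C2} implies that $h(t)\ne0$ for all $t$, so finitely many sets $J$ from Lemma \ref{lem:reduce} cover $I$. Each $\Phi(J\times F)$ is a purely $d$-unrectifiable Borel set of finite $\cH^d$-measure. By \eqref{reduce} and Theorem \ref{th:range}, $F$ is polar. \qed

\section{Linear stochastic wave equations}\label{s:SWE}

The mild solution of \eqref{SWE} is a centered Gaussian field with i.i.d.\ components, and we work with its continuous version. We use two facts from \cite[Section 4]{DS}. On every compact box in $(0,\infty)\times\R^k$,
\begin{equation}\label{SWE:metric}
 \|u_1(t,x)-u_1(s,y)\|_2^2\asymp(|t-s|+|x-y|)^{2-\beta}.
\end{equation}
Moreover, points are non-polar if $d<Q=2(k+1)/(2-\beta)$.

\subsection{Proof of Theorem \ref{th:SWE}}

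By \eqref{SWE:metric}, condition \eqref{C1} holds with $N=k+1$ and all $H_j=1-\beta/2<1$. Also,
\[
 \Var u_1(t,x)=c\int_0^t\int_{\R^k}\frac{\sin^2(s|\xi|)}{|\xi|^2}\,|\xi|^{\beta-k}\,\d\xi\,\d s=c't^{3-\beta}.
\]
Let $a=\|u_1(t,x)\|_2$, $b=\|u_1(s,y)\|_2$ and $\sigma=\|u_1(t,x)-u_1(s,y)\|_2$. Then
\[
 \Var(u_1(t,x)\,|\,u_1(s,y))=\frac{(\sigma^2-(a-b)^2)((a+b)^2-\sigma^2)}{4b^2}.
\]
On a compact box, $a\asymp b\asymp1$ and $|a-b|\lesssim|t-s|\lesssim\sigma^{2/(2-\beta)}$. So \eqref{C2} holds on all sufficiently small sub-boxes. Countably many of these cover $(0,\infty)\times\R^k$, and Theorem \ref{th:polar}(ii) applies to each. \qed

\section{Double points}\label{s:double}

The critical dimension for double points is $2Q$. Their absence in this dimension was proved by Talagrand \cite{T98} for fractional Brownian motion. Dalang, Lee, Mueller and Xiao \cite{DLMX} extended this to fields with a decomposition into independent frequency bands. Both papers also treat higher multiplicities, which we do not. For double points, a four-point condition is enough.

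\begin{theorem}
Suppose that \eqref{C1} holds with $H_j<1$ for at least one $j$, and that \eqref{LND} holds for $n=3$. If $d\ge2Q$, then $X$ is a.s.\ injective on $I$.
\end{theorem}

\begin{proof}
Let $I_1,I_2\subset I$ be disjoint compact boxes, and put $Z(s,t)=X(s)-X(t)$ on $I_1\times I_2$. The boxes are at positive distance, so \eqref{LND} gives
\[
 \Var(Z_1(s,t)\,|\,Z_1(s',t'))\ge\Var(X_1(s)\,|\,X_1(t),X_1(s'),X_1(t'))\gtrsim\rho^2(s,s').
\]
By symmetry, the same bound holds with $\rho^2(t,t')$. On the other hand, this conditional variance is at most
\[
 \Var(Z_1(s,t)-Z_1(s',t'))\lesssim\rho^2(s,s')+\rho^2(t,t').
\]
So $Z$ satisfies \eqref{C1} and \eqref{C2}, with $2N$ parameters and critical dimension $2Q$. By Theorem \ref{th:polar}(ii), $Z$ a.s.\ has no zero. Countably many products $I_1\times I_2$ cover $\{(s,t)\in I^2:s\ne t\}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} R.~J. Adler and J.~E. Taylor. \emph{Random Fields and Geometry}. Springer, 2007.

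\bibitem{AK} L.~Ambrosio and B.~Kirchheim. Currents in metric spaces. \emph{Acta Math.}, 185:1--80, 2000.

\bibitem{Assouad} P.~Assouad. Plongements lipschitziens dans $\R^n$. \emph{Bull. Soc. Math. France}, 111:429--448, 1983.

\bibitem{Bate} D.~Bate. Purely unrectifiable metric spaces and perturbations of Lipschitz functions. \emph{Acta Math.}, 224:1--65, 2020.

\bibitem{BCW} D.~Bate, M.~Cs\"ornyei, and B.~Wilson. The Besicovitch--Federer projection theorem is false in every infinite-dimensional Banach space. \emph{Israel J. Math.}, 220:175--188, 2017.

\bibitem{Besicovitch} A.~S. Besicovitch. On the fundamental geometrical properties of linearly measurable plane sets of points (III). \emph{Math. Ann.}, 116:349--357, 1939.

\bibitem{BLX} H.~Bierm\'e, C.~Lacaux, and Y.~Xiao. Hitting probabilities and the Hausdorff dimension of the inverse images of anisotropic Gaussian random fields. \emph{Bull. Lond. Math. Soc.}, 41:253--273, 2009.

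\bibitem{DLMX} R.~C. Dalang, C.~Y. Lee, C.~Mueller, and Y.~Xiao. Multiple points of Gaussian random fields. \emph{Electron. J. Probab.}, 26, 2021.

\bibitem{DMX} R.~C. Dalang, C.~Mueller, and Y.~Xiao. Polarity of points for Gaussian random fields. \emph{Ann. Probab.}, 45:4700--4751, 2017.

\bibitem{DN} R.~C. Dalang and E.~Nualart. Potential theory for hyperbolic SPDEs. \emph{Ann. Probab.}, 32:2099--2148, 2004.

\bibitem{DS} R.~C. Dalang and M.~Sanz-Sol\'e. Criteria for hitting probabilities with applications to systems of stochastic wave equations. \emph{Bernoulli}, 16:1343--1368, 2010.

\bibitem{DePauw} T.~De~Pauw. An example pertaining to the failure of the Besicovitch--Federer structure theorem in Hilbert space. \emph{Publ. Mat.}, 61:153--173, 2017.

\bibitem{EG} L.~C. Evans and R.~F. Gariepy. \emph{Measure Theory and Fine Properties of Functions}. CRC Press, 1992.

\bibitem{Federer} H.~Federer. \emph{Geometric Measure Theory}. Springer, 1969.

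\bibitem{HLX} Y.~Hakiki, C.~Y. Lee, and Y.~Xiao. Polarity of points for Gaussian random fields in critical dimension. arXiv:2604.08129, 2026.

\bibitem{KS} D.~Khoshnevisan and Z.~Shi. Brownian sheet and capacity. \emph{Ann. Probab.}, 27:1135--1159, 1999.

\bibitem{Kirchheim} B.~Kirchheim. Rectifiable metric spaces: local structure and regularity of the Hausdorff measure. \emph{Proc. Amer. Math. Soc.}, 121:113--123, 1994.

\bibitem{LX} C.~Y. Lee and Y.~Xiao. Polarity of points for systems of nonlinear stochastic heat equations in the critical dimension. arXiv:2305.18853, 2023.

\bibitem{LZ} C.~Y. Lee and T.~Zhang. Sharp moduli of continuity for Gaussian fields and stochastic PDEs via correlation bounds. arXiv:2607.20956, 2026.

\bibitem{Mattila} P.~Mattila. \emph{Geometry of Sets and Measures in Euclidean Spaces}. Cambridge University Press, 1995.

\bibitem{MT} C.~Mueller and R.~Tribe. Hitting properties of a random string. \emph{Electron. J. Probab.}, 7, 2002.

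\bibitem{OP} S.~Orey and W.~E. Pruitt. Sample functions of the $N$-parameter Wiener process. \emph{Ann. Probab.}, 1:138--163, 1973.

\bibitem{T95} M.~Talagrand. Hausdorff measure of trajectories of multiparameter fractional Brownian motion. \emph{Ann. Probab.}, 23:767--775, 1995.

\bibitem{T98} M.~Talagrand. Multiple points of trajectories of multiparameter fractional Brownian motion. \emph{Probab. Theory Related Fields}, 112:545--563, 1998.

\bibitem{Tasso} E.~Tasso. Besicovitch--Federer projection theorem for measures. arXiv:2511.12636, 2025.

\bibitem{X09} Y.~Xiao. Sample path properties of anisotropic Gaussian random fields. In \emph{A Minicourse on Stochastic Partial Differential Equations}, Lecture Notes in Math. 1962, pages 145--212. Springer, 2009.

\end{thebibliography}

\end{document}
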